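\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cW{\mathcal{W}}
\def\cK{\mathcal{K}}
\def\cC{\mathcal{C}}
\def\om{\omega}
\def\g{\gamma}
\def\La{\Lambda}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Res{\operatorname{Res}}
\newcommand{\per}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The classification of embedded minimal tori\\ with finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\sc Abstract.} {\footnotesize We prove that a complete embedded minimal surface in $\R^3$ with finite total curvature and genus one has exactly three ends. This is the genus one case of the Hoffman--Meeks conjecture. Combined with a theorem of Costa, it shows that the only such surfaces are the Costa torus and its Hoffman--Meeks deformations.}

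\section{Introduction}

In 1984, Costa \cite{co1} found a complete minimal torus with three embedded ends. Hoffman and Meeks \cite{hm} proved that it is embedded, and later deformed it into a $1$-parameter family of embedded tori, see \cite{hk}. Costa \cite{co2} showed that this family contains every embedded minimal torus with finite total curvature and three ends. Hoffman and Meeks conjectured that a complete embedded minimal surface with finite total curvature and genus $G$ has at most $G+2$ ends, see \cite{hk}.

L\'opez and Ros \cite{lr} proved the conjecture for $G=0$. In positive genus there are at least three ends, by Schoen \cite{sch}. Meeks, P\'erez and Ros \cite{mpr2} bounded the number of ends by a function of the genus, which is not explicit. Ros \cite{ros} proved that the space of tori with $r\geq5$ ends is compact, and Traizet \cite{t2} obtained further compactness theorems. These results leave open whether tori with four or more ends exist. We show that they do not.

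\begin{theorem}\label{main}
A complete embedded minimal surface in $\R^3$ with finite total curvature and genus one has exactly three ends.
\end{theorem}

A complete embedded minimal surface with finite topology is proper \cite{cm}, and it has finite total curvature if it has more than one end \cite{col}. Hence \cite{co2} gives the following classification.

\begin{corollary}
A complete embedded minimal surface in $\R^3$ with genus one, finite topology and more than one end is the Costa torus or one of its Hoffman--Meeks deformations.
\end{corollary}

\begin{remark}
The theorem fails for immersed tori, even with embedded ends \cite{ks}. Our argument says nothing about genus two or more.
\end{remark}

The proof uses the method with which P\'erez, Rodr\'\i guez and Traizet \cite{prt}, following Meeks, P\'erez and Ros \cite{mpr1}, classified the doubly periodic minimal tori with parallel ends. There, periods and fluxes are recorded by a holomorphic map $L$ between manifolds of the same dimension, so a surface that is isolated in its fiber can be deformed by prescribing its flux. A torus in $\R^3$ has one closed period too many for this. We therefore choose a component $W$ of its complement, and keep closed only the period of the cycle $A$ that bounds in $W$. The deformed surfaces are not embedded, but they still bound flat $3$-manifolds. Assuming that there are at least four ends, we proceed in three steps.
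\begin{itemize}
\item {\it Properness:} If the logarithmic growths of the ends and the vertical flux of $A$ are fixed and generic, the surfaces can only degenerate when the horizontal flux of $A$ tends to zero or to infinity.
\item {\it Uniqueness around the boundary:} When that flux tends to zero, the surfaces become planes joined by catenoids. There they have a vertical plane of symmetry, and are determined by the arrangement of their ends along the symmetry curves.
\item {\it Openness:} Every surface is isolated in its fiber of $L$, so its flux can be moved in any direction.
\end{itemize}
It follows that the original torus is symmetric, with an arrangement of ends that forces its symmetry curves to cross.

Two features are absent from \cite{prt}. First, $L$ may have many sheets, and we must prove that they never meet. We tell them apart by a combinatorial invariant of the symmetry curves, as Eremenko and Gabrielov \cite{eg} did for the Wronski map. Second, the vertical flux of $A$ is multivalued, and we must prevent the ends from winding indefinitely around the torus. We also borrow the deformation of \cite{lr}, the forces between catenoidal necks of \cite{t1}, and ideas from the maximum principle at infinity \cite{mr}. Minimal surfaces that bound immersed domains were studied through their fluxes by Cos\'\i n and Ros \cite{cr} and by Mazet \cite{maz}.

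Section~\ref{prelim} fixes the notation. Section~\ref{domains} studies flat manifolds with minimal boundary, and Section~\ref{moduli} introduces $L$. The three steps occupy Sections~\ref{proper}, \ref{catenoid} and \ref{open}. Theorem~\ref{main} is proved in Section~\ref{end}.

\section{Preliminaries.}\label{prelim}

\subsection{Weierstrass data.}
A {\it minimal surface} will be given by a compact Riemann surface $\overline M$ and meromorphic $1$-forms with $\om_1\om_2=dh^2$, such that
\[
\Phi=\big(\tfrac12(\om_2-\om_1),\tfrac i2(\om_2+\om_1),dh\big)
\]
has no zeros. The poles of $\Phi$ are the {\it ends}, and $M$ is their complement. The immersion $X=\Re\int\Phi$ is allowed to have periods. The Gauss map is $g=\om_1/dh$, and the unit normal $N$ points up where $g=\infty$. We write $\per{c}{\om}=\frac1{2\pi i}\int_c\om$. A cycle $c$ has zero period if and only if $\per c\Phi$ is real, and then $2\pi\per c\Phi$ is its flux.

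An end has {\it multiplicity} $m$ if $\Phi$ has a pole of order $m+1$ there. For $m\geq1$, the end is a multigraph that turns $m$ times over the exterior of a disk, with slope tending to zero. For $m=0$ it is a Scherk end. Its period is then nonzero, because a nonzero null vector is not real.

By a {\it torus} we mean a minimal surface of genus one whose periods are all parallel, and whose ends $z_1,\dots,z_r$ are horizontal, with multiplicity one and zero period. We put $\epsilon_i=1$ if $g(z_i)=\infty$ and $\epsilon_i=-1$ otherwise. The logarithmic growth of $z_i$ is $a_i=-\Res_{z_i}dh$. We write $a(I)=\sum_{i\in I}a_i$.

Suppose that $\om_1,\om_2$ have no residues at a point $x$, that one of them has a pole of order $m+1\geq2$ there, and that $dh$ has at most a simple pole, with residue $t$. If $G$ is a primitive of $\om_1$, then
\begin{equation}\label{res}
\Res_x(G\om_2)=\mp\,t^2/m,
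\end{equation}
with the minus sign when the pole belongs to $\om_1$. For two cycles on a torus, Riemann's bilinear relation becomes
\begin{equation}\label{bil}
\big|\per c{\om_1}\per{c'}{\om_2}-\per{c'}{\om_1}\per c{\om_2}\big|=\frac{|c\cdot c'|}{2\pi}\,\Big|\sum_i\epsilon_ia_i^2\Big|.
\end{equation}

\subsection{Limits.}\label{limits}
Let $M_n$ be a sequence of tori with $r$ ends. Here and below we pass to subsequences freely. Mark the ends, the zeros of $dh$ and the points where $g=1$. The marked curves converge to a stable nodal curve. It consists of a {\it root}, which is either a torus or a {\it cycle} of spheres, with trees of spheres attached by separating nodes.

We use the usual description of the limits of $1$-forms whose zeros and poles are marked, see \cite{bcggm}. On each component, each of $\om_1,\om_2,dh$, divided by suitable constants, converges away from the nodes to a nonzero meromorphic form. On the neck that replaces a node, each form is asymptotically a monomial. Since $g$ omits $0,1,\infty$ on the neck, $N$ is asymptotically constant there. This has the following consequences.
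\begin{itemize}
\item Each component $v$ has a {\it scale} $\lambda_v=\lambda_v(n)$ such that $\Phi/\lambda_v\to\Phi_v\neq0$. We denote by $M_v$ the possibly branched surface defined by $\Phi_v$. We call $v$ {\it flat} if its Gauss map is constant. If this constant is vertical, one of $\om_1,\om_2$ is {\it dominant} and the other is negligible.
\item Away from the nodes, $\Phi_v$ has no zeros. Its poles there are double, and are the marked ends that lie on $v$.
\item Each node has a multiplicity $m\geq0$, and the normals on its two sides agree. If $m=0$, it is a Scherk end on both sides and the two scales are comparable. If $m\geq1$, it is an end of multiplicity $m$ on one side. On the other side it is a {\it puncture}, where $\Phi_v$ vanishes to order $m-1$. The scale on the side of the puncture is much larger.
\end{itemize}

\section{Minimal domains.}\label{domains}

We say that a minimal surface $M$ {\it bounds} $W$ if $W$ is a complete connected flat $3$-manifold with $\partial W=M$, carrying a parallel orthonormal coframe that extends $dX$, and $N$ points into $W$. A cycle that bounds in $W$ has zero period. In this Section all surfaces are nonflat and have parallel periods.

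A {\it barrier} is a surface whose mean curvature vector points strictly to one side. By the maximum principle, a barrier in $W$ cannot touch $M$ on that side at an interior point. So a compact barrier that moves toward that side lifts to $W$ throughout the motion, provided that its initial position and its boundary do. We call this {\it sweeping}.

\subsection{The ends of $W$.}
Let $e$ be a unit vector and let $N(p)\cdot e>0$. Follow the segment from $p$ in the direction $e$ until it returns to $M$. Let $d(p)\in(0,\infty]$ be its length and $T(p)$ its endpoint. Then $d$ is lower semicontinuous and $T$ is injective. The {\it shadow} of a curve $\Gamma\subset M$ is $T^{-1}(\Gamma)$. Measured in the projection along $e$, its length is at most that of $\Gamma$. We call $e$ {\it generic} if it is neither parallel to a nonzero period nor orthogonal to the normal at an end. In that case the curve $Z=\{N\cdot e=0\}$ is compact.

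\begin{lemma}\label{cont}
Let $e$ be generic. Along a path in $\{N\cdot e>0\}$ that avoids the shadow of $Z$, either $d\equiv\infty$, or $d$ is finite and $T$ is continuous.
\end{lemma}
\begin{proof}
Where $d$ is finite the segment meets $M$ transversally, so $T$ is smooth nearby. Consider an interval of the path on which $d$ is finite. Its image under $T$ has bounded projection along $e$. The ends have bounded slope, and the rest of $M$ develops within bounded distance of a line not parallel to $e$. Hence $d$ is bounded on the interval, and it remains finite at its extremes.
\end{proof}

\begin{lemma}\label{cap}
Let $E\subset M$ be a multigraph of slope at most $1$ over the sector $\{\rho_0\leq\rho\leq20\rho_0,\ |\theta|\leq2\pi\}$ of $e^\perp$, with $d\geq100\rho_0$ on $E$. Then $E$ closes up after one turn, and the disk $\{\rho\leq\rho_0\}$ at height $40\rho_0$ over $E$ lifts to $W$. In particular, the resulting loop of $E$ bounds a disk in $W$.
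\end{lemma}
\begin{proof}
Normalize so that $\rho_0=1$, $e$ is vertical and $x_3=0$ at the point $\rho=1,\theta=0$ of $E$. The region $30\leq x_3\leq50$ over the sector lifts to $W$. Sweep with the barriers
\[
x_1=t+\tfrac1{10}\big((x_3-40)^2-2x_2^2\big),\qquad |x_2|\leq2,\quad|x_3-40|\leq10,
\]
as $t$ decreases from $2$ to $-3$. The first barrier and all the boundaries lie in that region. So the disk $\rho\leq3/2$ at height $40$ lifts. The segments issued from the points of $E$ with $\rho=3/2$ and $\theta=\pm\pi$ then meet in $W$, and these points coincide.
\end{proof}

An end is a {\it cap} if it has multiplicity one and zero period, and $W$ contains the whole region on its inner side, outside a compact set. Two ends form a {\it slab} if they have the same multiplicity and opposite normals, and $W$ contains the region between them. The loop around a cap bounds in $W$. The loops around the two ends of a slab are homotopic in $W$ up to orientation.

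\begin{lemma}\label{ends}
If $M$ bounds $W$, every end with $m\geq1$ is a cap or belongs to a slab. If all the ends have $m\geq1$, then $W$ is the union of a compact set and the regions of its caps and slabs.
\end{lemma}
\begin{proof}
Let $E$ be the end, and take a generic $e$ close to its normal. Let $M_0$ be a compact set that contains $Z$ and whose complement consists of the ends. The shadows of $Z$ and $\partial M_0$ have finite length. So they miss a connected set $\Gamma\subset E$ made of a ray and a divergent sequence of loops. We apply Lemma~\ref{cont} on $\Gamma$.

Suppose $d\equiv\infty$ on $\Gamma$. If $d$ had a finite minimum between two of the loops, a translate of $E$ would touch $M$ from inside, and the strong maximum principle would propagate the contact to the loops. So $d\equiv\infty$ near infinity. By Lemma~\ref{cap}, whose proof now applies at all greater heights, $E$ is a cap.

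Otherwise $T(\Gamma)$ lies in $M_0$ or in a single end $E'$. The projections of the loops turn around larger and larger disks, so $T(\Gamma)$ lies neither in $M_0$ nor in a Scherk end. As $T$ is injective and $d>0$, the end $E'$ is a multigraph over $E$, parallel to it and with the same multiplicity. Let $d'$ be its height over $E$. A negative minimum of $d-d'$ between two loops is excluded as before, using translates of $E'$. So $E$ and $E'$ form a slab.

Finally, consider points of $W$ outside these regions. Their nearest points in $M$ stay in a compact set. If their distance to $M$ were unbounded, a halfspace would touch $M$ from inside, and $M$ would be flat.
\end{proof}

Suppose that $M$ has genus one and that its ends have $m=1$ and zero period. Cut off the caps and slabs of $W$, and attach a $2$-handle along each slab. We obtain a compact manifold $\overline W$ with boundary $\overline M$. By Poincar\'e duality, the kernel of $H_1(\overline M,\R)\to H_1(\overline W,\R)$ is spanned by a primitive integer class $A$. We call $A$ the {\it meridian}. It has zero period.

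\begin{lemma}\label{deform}
Let $M$ be a torus that bounds $W$. Let $M'$ be a torus with Weierstrass data close to those of $M$, on which $A$ has zero period. Suppose that in each slab the growth of the upper end of $M'$ is at least that of the lower end. Then $M'$ bounds a manifold diffeomorphic to $W$, with the same caps, slabs and meridian.
\end{lemma}
\begin{proof}
By duality there is a closed $1$-form $\vartheta$ on $W$ that vanishes on the caps and slabs and is nontrivial on $\overline M$. Adding a small vector multiple of $\vartheta$ to the coframe, we give $W$ the periods of $M'$. Over a compact set, $M'$ is then a small normal graph over $M$, and we move the boundary to it. The width of a slab of $M$ is $\alpha\log\rho+\beta+o(1)$ with $\alpha\geq0$. If $\alpha=0$ then $\beta>0$, since a positive solution of the linear equation satisfied by the width cannot decay. So the corresponding ends of $M'$ are disjoint, and we use the region between them. Caps are treated in the same way.
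\end{proof}

\subsection{Limits of minimal domains.}
In this Subsection, $M_n$ is a sequence of tori with $r$ ends that bound manifolds $W_n$.

\begin{proposition}\label{closed}
Let $v$ be a nonflat component of the limit. Then its punctures have $m=1$, and $M_v$ bounds a manifold $W_v$. For $n$ large, any compact subset of $W_v$ that avoids the punctures embeds almost isometrically in $\lambda_v^{-1}W_n$, with boundary going to boundary.
\end{proposition}
\begin{proof}
We rescale so that $\lambda_v=1$.

{\it Step 1: a collar over compact sets.} As $M_v$ is not flat, every large compact domain $\Omega$ that avoids the nodes is unstable. A small perturbation of its first eigenfunction gives a function $\psi$ that is positive in the interior, vanishes on $\partial\Omega$, and satisfies $(\Delta-2K)\psi>0$ on $\Omega$, where $K$ is the Gaussian curvature. The normal graphs of $t\psi$ over $M_n$ are barriers for $0<t\leq t_0$, with $t_0$ independent of $n$. By sweeping, normal segments of a fixed length over any compact subset lie in $W_n$.

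{\it Step 2: a uniform collar.} Let $x$ be an end, $e=N(x)$, and $z$ a conformal coordinate centered at $x$. Near $x$, the minimal surface equation for small displacements along $e$ is the Laplace equation in $z$, up to terms of lower order. Hence the surfaces
\begin{equation}\label{loglog}
X+\big(s-\eta\log\log|z|^{-1}\big)e
\end{equation}
are barriers for small $\eta>0$. We sweep with the compact parts of them that lie over $M_n$, and then let $\eta\to0$. This shows that the lower bound for $d$ on a loop around $x$ persists on the end, in the limit $n\to\infty$.

Now let $x$ be a puncture, $e=N(x)$, and $\rho$ the distance to the normal line at $x$. Near $x$, the surfaces $X+\eta(\sqrt\rho-\sqrt{\rho_1})e$, $\rho\geq\rho_1$, are barriers for all $\eta,\rho_1>0$. They give $\liminf d\geq c\sqrt\rho$ with $c>0$. Lemma~\ref{cap} applies for all small $\rho_0$. So $m=1$, and every compact subset of a fixed punctured halfball at $x$ lifts to $W_n$.

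Thus $M_v$ is unbranched and has a collar of uniform width. A thinner collar is embedded, because the interiors of these halfballs miss $M_n$.

{\it Step 3: completeness.} For $\eta>0$, take the pointed limit of the component of $\{\operatorname{dist}(\cdot,M_n)>\eta\}$ that meets the collar. There is no collapse, since a short geodesic loop could be translated back into the collar. The union of these limits as $\eta\to0$ is a flat manifold $V$, and $W_v=V\cup M_v$ has boundary $M_v$. Let $F$ be the set added by its metric completion. Points of $F$ are limits of points of $M_n$. We must show that $F$ is empty.

Otherwise $\delta=\operatorname{dist}(M_v,F)$ is finite and positive. Almost shortest segments from $M_v$ to $F$ are almost normal to $M_v$. Let $x$ be a point or an end of $M_v$ at which $\delta$ is attained or approached, and put $e=N(x)$. Take a small disk $D$ around $x$ with $N\neq e$ on $\partial D$, and a small $s>0$. The translate $D+se$ is at distance $\delta-s$ from $F$, and its boundary is strictly farther.

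Bend $D+se$ slightly into a barrier, using (\ref{loglog}) if $x$ is an end and adding $\eta|z|^2e$ if not. In the first case, cut the barrier where it returns to $M_v$. The distance to $F$ has an interior minimum on the barrier, smaller than $\delta$. It is realized by a segment in $V$, normal to the barrier and leaving on the side of its mean curvature vector. Translating the barrier along this segment, we obtain for large $n$ a barrier that touches $M_n$ from inside. This is a contradiction.
\end{proof}

\begin{proposition}\label{nobranch}
Every separating node has $m=1$. If the root is a torus $v$, then $v$ is not flat, and the meridian of $W_v$ is that of $W_n$ for $n$ large.
\end{proposition}
\begin{proof}
A separating curve has zero period, so $m\neq0$. Suppose that some separating node has $m\geq2$, and choose one farthest from the root. Let $u$ be the sphere beyond it.

If $u$ is flat, then $\Phi_u$ is a null vector times the differential of a rational function, which is ramified at our node. This function has a second ramification point, which must be a node with $m\geq2$. If $u$ is not flat, our node is an end of $M_u$ by Proposition~\ref{closed}. By Lemma~\ref{ends} it forms a slab with another end of the same multiplicity. Both cases contradict our choice.

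If the root is a flat torus $v$, then $\Phi_v$ has no zeros, hence no poles. Its periods then span a plane, whereas those of $M_n$ are parallel. Finally, the meridian of $W_v$ bounds a compact chain together with loops around ends, and this chain can be transplanted to $W_n$.
\end{proof}

\begin{lemma}\label{LR}
If a torus $M$ bounds, then the flux of its meridian is not vertical.
\end{lemma}
\begin{proof}
Otherwise $\om_1$ and $\om_2$ have zero integral on $A$. The L\'opez--Ros deformation $(t\om_1,\om_2/t,dh)$ then consists of tori with fixed growths, on which $A$ has zero period. By Lemma~\ref{deform} and Propositions~\ref{closed} and \ref{nobranch}, they bound for all $t>0$. As $t\to\infty$ the root is a flat torus, contrary to Proposition~\ref{nobranch}.
\end{proof}

\section{The moduli space $\cW$ of Weierstrass representations.}\label{moduli}

Fix $r\geq4$ and put $k=\lfloor r/2\rfloor$. An element of $\cW$ consists of a curve $\C/(\Z+\tau\Z)$, distinct points $z_1,\dots,z_r$ on it, a spin structure, and two meromorphic spinors $s_1,s_2$ without common zeros. The poles of $s_1$ are the $z_i$ with $i$ odd, those of $s_2$ are the $z_i$ with $i$ even, and all are simple. We call $A$ the class of the period $1$. We identify data that differ by the sign of $(s_1,s_2)$, or by an isomorphism that preserves $A$ and the labels. As in \cite{ks}, we put
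\[
\om_1=s_1^2,\qquad\om_2=s_2^2,\qquad dh=s_1s_2 .
\]
By the Riemann--Roch Theorem, $\cW$ is a complex manifold of dimension $2r$.

\subsection{The ligature map.}
The {\it ligature map} $L$ lists the residues of $\om_1,\om_2,dh$ and their integrals along $A$. The Residue Theorem leaves $2r$ independent entries. So $L$ is a holomorphic map to $\C^{2r}$, defined locally once a curve representing $A$ is chosen. We say that an element of $\cW$ {\it closes periods} if $\om_1,\om_2$ have no residues, the $a_i$ are real, and
\[
\per A{dh}=f\in\R,\qquad\per A{\om_2}=-\per A{\om_1}=b>0 .
\]
The value of $L$ is then determined by $(a,f,b)$. Another choice of curve changes $f$ by an integer combination of the $a_i$.

\begin{definition}
Let $\cA\subset\cW$ be the set of elements that close periods and bound a manifold $W$ with the following properties. The meridian is $A$. The slabs are $\{z_{2j-1},z_{2j}\}$, $1\leq j\leq k$, and their loops are independent in $H_1(W,\R)$. If $r$ is odd, $z_r$ is a cap.
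\end{definition}

We call {\it floors} the ends $z_{2j-1}$ of the slabs, and {\it ceilings} the ends $z_{2j}$. On $\cA$ we have
\begin{equation}\label{slab}
a_{2j}\geq a_{2j-1},\qquad 1\leq j\leq k.
\end{equation}
The kernel $\cK$ of $H_1(M,\R)\to H_1(W,\R)$ has dimension $r-k$. It is spanned by a lift of $A$, the loop of the cap, and the sums of the two loops of each slab.

\begin{lemma}\label{clopen}
Among the elements of $\cW$ that close periods and satisfy (\ref{slab}), the set $\cA$ is open and closed. The kernel $\cK$ is locally constant on $\cA$.
\end{lemma}
\begin{proof}
Openness is Lemma~\ref{deform}. If $M_n\to M$, then $M$ bounds a manifold $W$ by Proposition~\ref{closed}, and every cycle that bounds in $W$ bounds in $W_n$ for $n$ large. As the slab loops are independent in $W_n$, the manifold $W$ has the same slabs, cap and meridian, and its slab loops are independent. The two kernels have the same dimension, so they coincide.
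\end{proof}

\begin{definition}
A surface $M\in\cA$ is {\it symmetric} if it has an antiholomorphic involution that fixes the ends and conjugates $\om_1,\om_2,dh$, and whose fixed set consists of two ovals $O_-,O_+$ as follows. Each oval crosses $A$ once, $O_-$ contains the floors, and $O_+$ contains the ceilings and the cap.
\end{definition}

Symmetry is a closed condition. Orient the ovals in the direction in which $|e^{2\pi iz}|$ increases. The ends cut $O_+$ into $r-k$ arcs, and intersection with these arcs is an isomorphism from $\cK$ to $\R^{r-k}$. So for each arc there is a unique lift $c\in\cK$ of $A$ that has zero intersection with the other arcs. We attach to the arc the number $t=\per c{dh}$. The {\it type} of $M$ is the cyclic order of the ends on $O_+$, together with these numbers. It is constant along a path of symmetric surfaces with $a$ and $f$ fixed.

\subsection{Generic parameters.}
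We call $a$ {\it generic} if it is rational, $\sum a_i=0$, (\ref{slab}) holds, and the following conditions are met, for all proper nonempty sets $I$ of ends:
\begin{enumerate}
\item $a(I)\neq0$ and $\sum_i\epsilon_ia_i^2\neq0$;
\item $a(I)^2\neq\pm\sum_{i\in I}\epsilon_ia_i^2$ when $|I|\geq2$;
\item if $r$ is odd, $a_{2j}+a_r>0$ for $1\leq j\leq k$.
\end{enumerate}
The first two conditions exclude finitely many proper algebraic subsets of the hyperplane $\sum a_i=0$. For generic $a$, let $q>0$ generate the group $\sum\Z a_i$. Given a transcendental number $f_0$, we denote by $\cA(a,f_0)$ the closed set of surfaces in $\cA$ with growths $a$ and $f\in f_0+q\Z$.

\section{Properness.}\label{proper}

In this Section $M_n$ is a sequence in $\cA$ with fixed growths $a$ and with $b$ bounded above. We omit the index $n$.

Let $\g$ be a shortest closed geodesic of the flat torus $\overline M$. Let $z$ be the flat coordinate in which $\g$ has period $1$, and put $\zeta=e^{2\pi iz}$. Complete $\g$ to a reduced basis by a cycle $\beta$ with period $\tau'$, and write $A=\ell\beta+j\g$. The root is a cycle exactly when $\Im\tau'\to\infty$. In that case a multiple of $\zeta$ is a coordinate on each sphere of the cycle, with nodes at $0$ and $\infty$.

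Put $\kappa=\per\g{dh}$ and $\La=1+|\kappa|$. Translating $\g$ changes $\kappa$ by a bounded amount, and
\begin{equation}\label{dh}
dh=\Big(2\pi i\kappa-\sum\frac{a_i}{z-z_i}+O(1)\Big)dz,
\end{equation}
where the sum is over the ends near $z$. So $dh=O(\La)$ on every component and every neck. In particular, a component of scale much larger than $\La$ is flat and horizontal. We write $p_i=\per\g{\om_i}$.

\begin{lemma}\label{cycle}
Suppose that the root is a cycle, and that $|\per\g\Phi|/\La$ is bounded away from zero, uniformly over the translates of $\g$. Then $p_1,p_2=o(\La)$ and the cycle has the following structure.
\begin{enumerate}
\item It contains nonflat {\em low} components, of scale comparable to $\La$, whose two cycle nodes are ends with $m\geq1$. If $\g\neq\pm A$, these two ends form a slab.
\item Consecutive low components are joined by chains of flat horizontal components. Each chain has one {\em high} component, whose two cycle nodes are punctures. We call the others {\em intermediate}.
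\item The multiplicity $m$ is constant along a chain. On each of its components, the dominant form converges after scaling to $dR$, where $R$ is a M\"obius function of $\zeta^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every component of the cycle has scale at least a constant times $\La$. So a cycle node with $m\geq1$ is a puncture of a flat horizontal component. On its neck $g\to0$ or $g\to\infty$, which gives $p_1=o(\La)$ or $p_2=o(\La)$ respectively.

If $\g=\pm A$, no cycle node has $m=0$, since $A$ has zero period. Suppose that $\g\neq\pm A$ and that all cycle nodes have $m=0$. Then all scales along the cycle are comparable to $\max|p_i|$, and
\[
\per A{\om_i}=(\ell\tau'+j)\,p_i+O(\ell\max|p_i|).
\]
As $\ell\neq0$, this forces $b\to\infty$, which is excluded.

Hence some component $w$ has a cycle end with $m\geq1$, while its other cycle node is not a puncture. No such $w$ is flat. Indeed, $\Phi_w$ would have poles of total order at least three, hence a zero at a separating node, contrary to Proposition~\ref{nobranch}.

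If $\g=\pm A$, then $|p_1|=|p_2|=b$, so both are $o(\La)$. If $\g\neq\pm A$, then $\g$ is nontrivial in $H_1(\overline W_n,\R)$, while separating curves are trivial. By Proposition~\ref{closed} and Lemma~\ref{ends}, the cycle end of $w$ forms a slab with the other cycle node. The normals there are opposite, so again $p_1,p_2=o(\La)$. A node with $m=0$ would now have a nonzero null residue that is vertical, which is impossible.

This proves items 1 and 2. On a component of a chain the dominant form has no residues in the limit. By Proposition~\ref{nobranch}, its primitive $R$ is ramified at most at $\zeta=0,\infty$. Item 3 follows.
\end{proof}

We need two more functions on $\cA$, defined in the coordinate where $A$ has period $1$. The first is $P=\frac12\Re\int_0^\tau(\om_2-\om_1)$. The second is the average $\bar f$ of $\per c{dh}$ over the closed geodesics $c$ in the class $A$. Both are continuous.

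\begin{proposition}\label{large}
Suppose that $\La\to\infty$. Then the root is a cycle, $\g=\pm A$ and $P\to+\infty$. Moreover $\Im\tau=O(\log P)$, and the scales along the cycle are $O(P)$. If $a$ is generic, the distance from $\bar f-f$ to $(q/n_0)\Z$ tends to zero, where the integer $n_0$ depends only on $r$.
\end{proposition}
\begin{proof}
On the root, $dh/\kappa\to d\zeta/\zeta$. Suppose that the root is a torus $v$. By Proposition~\ref{nobranch} it is nonflat, so its scale is comparable to $\La$. Its ends are horizontal, because its height differential has no poles. As $b/\La\to0$, its meridian has vertical flux. This contradicts Lemma~\ref{LR}. So Lemma~\ref{cycle} applies.

Consider a high component on which $\om_2$ is dominant, with scale $\lambda$. There $\om_2/\lambda\to-D\,d\xi/(\xi-1)^2$, where $\xi$ is a multiple of $\zeta^m$ and $D=R(\infty)-R(0)\neq0$. Computing the residue of $\om_1=dh^2/\om_2$ at $\zeta=0$, we find that the integral of $\om_2$ across the chain is
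\begin{equation}\label{disp}
\lambda D\,(1+o(1))=\frac{2\kappa^2}{m\,p_1}\,(1+o(1)).
\end{equation}
The integral of $\om_1$ across this chain is $O(\La)$. Between the high component and each adjacent low component, $\log|\zeta|$ varies by
\begin{equation}\label{length}
\tfrac1m\log(\lambda/\La)+O(1).
\end{equation}
The same statements hold with the indices exchanged.

Suppose that $\g\neq\pm A$. The two cycle ends of a low component have growths $\pm\Re\kappa/m$, to leading order. They form a slab, and the end with the upward normal cannot have the larger growth. The normals alternate from chain to chain, so two consecutive low components give opposite inequalities. Hence $\Re\kappa=o(\La)$. The equation $\Re\int_Adh=0$ then gives $j=O(\ell\Im\tau')$.

Assume $|p_1|\leq|p_2|$, the other case being similar. By (\ref{disp}), the chains where $\om_2$ is dominant contribute to $\int_\beta\om_2$ in the same direction, so this integral is comparable to $\La^2/|p_1|$. By (\ref{length}), $\Im\tau'=O(\log(\La/|p_1|))$. Therefore $j\int_\g\om_2$ is negligible against $\ell\int_\beta\om_2$, and $b\to\infty$. This contradiction shows that we may take $\g=A$.

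Now $p_2=-p_1=b$, and $\kappa$ is real. The path from $0$ to $\tau$ runs from $\zeta=\infty$ to $\zeta=0$. So (\ref{disp}) gives $P\sim(\kappa^2/b)\sum1/m$, where the sum is over the chains. The bounds on the scales and on $\Im\tau$ follow from (\ref{disp}) and (\ref{length}).

It remains to prove the last assertion. By (\ref{length}), and since $m\leq r$, the values of $\Im z/\Im\tau$ on the low and high components differ by multiples of $1/n_0$, up to $o(1)$. So it suffices to show that no end lies in a tree attached to an intermediate component. Such a tree is attached at a puncture, since the only pole of $R$ is a cycle node.

Suppose that it contains $z_i$, and put $w=\La(z-z_i)$. By (\ref{dh}),
\[
dh\to\varphi(w)\,dw,\qquad\varphi(w)=c-\sum_{l\in I}\frac{a_l}{w-w_l},
\]
with $c\neq0$. Here $I$ is a proper set of ends, so $a(I)\neq0$. The function $\varphi$ has a zero and a pole, so the $w$-sphere is a component $u$ of the tree.

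On each component from the root to $u$, the rescaled limit of $dh$ has a double pole at the node facing the root. This cannot happen at a horizontal end of multiplicity one of a nonflat surface. By induction, each of these components is flat and horizontal. Each is unramified, so that node is its only end. Hence on $u$ the dominant form converges after scaling to $dw$, and the other one to $\varphi^2dw$. The latter has nonzero residue $2c\,a(I)$ at infinity. But $\om_1$ and $\om_2$ have zero integral on separating curves.
\end{proof}

\begin{proposition}\label{bounded}
Suppose that $M_n\in\cA(a,f_0)$ and that $\La$ is bounded. Then one of the following holds for a subsequence.
\begin{enumerate}
\item $M_n$ converges in $\cA$.
\item $b\to0$ and $\g=\pm A$. The low components are coverings of vertical catenoids, and the high ones have scale comparable to $1/b$. All the ends converge to distinct points of the high components.
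\end{enumerate}
In case 2, an end that is not a pole of $R$ is joined to its high component by a vertical catenoid of scale one.
\end{proposition}
\begin{proof}
We begin with an observation. Let a proper set $I$ of ends converge to a single point of a component of the root. The limit of $dh$ has residue $-a(I)\neq0$ there. Normalize $\om_1,\om_2$ by reciprocal factors so that both converge. By Proposition~\ref{nobranch}, one of the limits has a double pole at that point. Integrating $G\om_2$ around it and using (\ref{res}), we obtain $a(I)^2=\pm\sum_I\epsilon_ia_i^2$. So $|I|=1$.

Suppose that the root is a torus. It is nonflat, so it has at least two ends, and each of them absorbs a proper set of the $z_i$. Its scale is therefore comparable to $1$, and no ends collide. So $M_n$ converges in $\cW$. The limit has $b>0$ by Lemma~\ref{LR}, and lies in $\cA$ by Lemma~\ref{clopen}.

Suppose that the root is a cycle. If $\g\neq\pm A$, then (\ref{bil}) bounds $\max|p_i|$ from below, which contradicts Lemma~\ref{cycle}. So we may take $\g=A$. The values of $\per\g{dh}$ are bounded and lie in $f_0+q\Z$, so they are transcendental and may be taken independent of $n$. Lemma~\ref{cycle} applies, and $b\to0$.

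Consider a component of the cycle of scale $\lambda$, with $\om_1,\om_2$ normalized as above. The integrals of the smaller form along $A$ show that $\lambda b$ is bounded. If $\lambda b\to0$, the limits have no residues. Then (\ref{res}) and the Residue Theorem give
\begin{equation}\label{sum}
\pm t^2/m\pm t'^2/m'+\sum\pm a(I_l)^2=0 .
\end{equation}
Here $t,t'$ are the values of $\per\g{dh}$ on the two cycle necks, and the $I_l$ are the sets of ends that converge to the various points of the component. Thus $t-t'=\pm\sum a(I_l)$. As $t$ is transcendental, the first two signs are opposite, $m=m'$ and $t=t'$. So the component carries either no ends or all of them.

On a high component the first two signs agree. Hence its scale is comparable to $1/b$, and it carries ends, because $R$ has poles. The other components have $\lambda b\to0$, so they carry no ends. On a low component we get $dh=t\,d\zeta/\zeta$, and $g$ is a multiple of $\zeta^{\pm m}$. There are at least two high components, so our observation shows that the ends do not collide.

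Finally, let $z_i$ converge to a regular point of $R$. By the argument principle, $dh$ has no zeros near $z_i$, and the dominant form has neither zeros nor poles there. In the coordinate $w=(z-z_i)/b$, the dominant form converges to a multiple of $dw$, and $dh\to-a_i\,dw/w$. This is a catenoid.
\end{proof}

\begin{theorem}\label{thproper}
Let $a$ be generic, $f_0$ transcendental and $b_0>0$. On each connected component $\cC$ of $\cA(a,f_0)\cap\{b\leq b_0\}$, the function $\La$ is bounded and $b:\cC\to(0,b_0]$ is proper.
\end{theorem}
\begin{proof}
If $\La$ is unbounded on $\cC$, so is $\bar f$, by Proposition~\ref{large}. As $\cC$ is connected, it contains a sequence with $|\bar f|\to\infty$ and with $\bar f$ at distance $q/(2n_0)$ from $f_0+(q/n_0)\Z$. Along this sequence $\La\to\infty$, by Proposition~\ref{bounded}. This contradicts Proposition~\ref{large}. Properness now follows from Proposition~\ref{bounded}.
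\end{proof}

\section{Uniqueness of solutions around the catenoidal limits.}\label{catenoid}

In this Section $M_n$ is a sequence as in case 2 of Proposition~\ref{bounded}. For $n$ large, $M_n$ consists of almost horizontal {\it sheets} joined by catenoids, the latter possibly covered several times. The sheets of the cycle are the high components. Each of the other sheets is a {\it leaf}: it contains one end and is joined to a sheet of the cycle by one catenoid. We orient the cycle in the direction of increasing $|\zeta|$.

\subsection{Tubes and holes.}
A catenoid is a {\it tube} if $N$ points toward its axis, and a {\it hole} otherwise. Apply Proposition~\ref{closed} and Lemma~\ref{ends} to it. The ends of a tube cannot form a slab, whose width would decrease like $-\log\rho$. So they are caps: a tube has $m=1$, and its waist bounds in $W_n$. For a hole, vertical segments near the waist join the lower half to the upper half. By Lemma~\ref{cont} this persists on the whole lower half.

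\begin{lemma}\label{holes}
Every catenoid has $m=1$, and every sheet contains one end. The two sheets of each slab are joined by one hole, and there are no other holes.
\end{lemma}
\begin{proof}
Let $S$ and $S'$ be the lower and upper sheets of a hole. Take in $M_n$ a generic vector $e$ very close to the vertical. The curve $Z$ runs near the waists, so its shadow has bounded length. Start at a point of $S$ at a large fixed distance from the hole, where $T$ takes values in $S'$. We can join this point, avoiding the shadow, to a similar point near any other catenoid of $S$, and to large loops around any end of $S$.

By Lemma~\ref{cont}, $T$ maps these paths into $S'$. So each end of $S$ forms a slab with an end of $S'$, and any other hole of $S$ also leads to $S'$. In the latter event the two holes form the cycle. A path from one hole to the other, its image under $T$, and two short arcs across the waists then bound a disk in $W_n$. This closed curve crosses $A$ once, which is impossible because $A$ is the meridian.

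The same argument applies to $S'$. So each sheet has at most one hole. A sheet with $m\geq2$ would have two, since tubes have $m=1$. Hence $m=1$ everywhere. Finally, the loop around the end of a sheet without holes is a sum of waists of tubes. It bounds in $W_n$, so that end is the cap.
\end{proof}

We call the sheets floors, ceilings or cap, after their ends. A tube joins a ceiling to a floor or to the cap. The cycle passes through each slab once, entering and leaving by tubes. If the two tubes lie on different sheets of the slab, the hole belongs to the cycle. If they lie on the same sheet, the other sheet is a leaf. The cap either lies on the cycle with two tubes, or is a leaf attached to a ceiling of the cycle.

\subsection{The limit configuration.}
On each sheet we use as coordinate the limit $u$ of $b\int\om_2$ if it is a ceiling, and of $-b\int\om_1$ otherwise. The end is at $u=\infty$, and the catenoids are at points $u_e$. We have $dh\to\sum c_e\,du/(u-u_e)$. On a given sheet, $c_e$ has one sign for tubes and the opposite sign for holes. We call $|c_e|$ the {\it size} of the catenoid.

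The smaller of $\om_1,\om_2$ is asymptotic to $\pm b\big(\sum c_e/(u-u_e)\big)^2du$. Its periods give
\begin{equation}\label{force}
2c_e\sum_{l\neq e}\frac{c_l}{u_e-u_l}=
\begin{cases}-1&\text{where the cycle enters the sheet,}\\
\phantom{-}1&\text{where it leaves,}\\
\phantom{-}0&\text{at the other catenoids.}\end{cases}
\end{equation}
Multiplying by $u_e$ and adding, we obtain on each sheet of the cycle
\begin{equation}\label{D}
u_{\rm out}-u_{\rm in}=2\sum_{e<l}c_ec_l .
\end{equation}
This number is positive on the cap. It is negative on a floor or a ceiling. Indeed, by (\ref{slab}), twice the size of the hole of a slab is at least the total size of its tubes.

\begin{lemma}\label{config}
On each sheet of the cycle the points $u_e$ are real, up to translation, and form a nondegenerate solution of (\ref{force}). A hole that leads to a leaf lies between $u_{\rm in}$ and $u_{\rm out}$. A tube that leads to a leaf lies outside that segment, beyond a tube of the cycle. The solution is determined by the $c_e$ and the choice of this tube.
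\end{lemma}
\begin{proof}
The system consists of (\ref{D}) and the equations of the leaves. These are invariant under affine maps, so we may place the two cycle points at $0$ and $1$. We may also give positive signs to the tubes. Let $H$ be the size of the hole, and $y=a_r$ that of the tube to the cap when the cap is a leaf. On a ceiling that carries this leaf, condition 3 of genericity says that $H$ exceeds the total size of the tubes of the cycle on that ceiling.

A single leaf lies at the zero of $\varphi(u)=c/u+c'/(u-1)$, where $c,c'$ belong to the two cycle points. If the leaf is attached by a hole, then $c,c'>0$ and the zero is in $(0,1)$. If it is the cap, we may assume $c=-H$, and then $0<c'<H$. The zero is $H/(H-c')>1$.

Suppose there are two leaves, the hole at $x$ and the cap at $w$. Then $c,c'>0$ and $s=c+c'<H$. The equations are $(w-x)\varphi(x)=y$ and $(w-x)\varphi(w)=H$, that is,
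\[
(sx-c)(w-x)=y\,x(x-1),\qquad(sw-c)(w-x)=H\,w(w-1).
\]
These conics are distinct, the first is irreducible, and both contain $(0,0)$ and $(1,1)$. So there are at most two other solutions, counted with multiplicity.

As $x$ runs over $(0,c/s)$, the first equation makes $w$ increase from $0$ to $+\infty$. The function $(w-x)\varphi(w)$ tends to $+\infty$ as $w\downarrow1$, and to $s<H$ as $w\to\infty$. So there is a solution with $0<x<1<w$. By symmetry there is one with $w<0<x<1$. These are all the solutions, and they are simple.
\end{proof}

\subsection{The Inverse Function Theorem.}

\begin{theorem}\label{thcat}
For $n$ large, $M_n$ is symmetric and is a regular point of $L$. If $M_n'$ is another such sequence with the same values of $b$ and the same type, then $M_n'=M_n$ for $n$ large.
\end{theorem}
\begin{proof}
Take a Riemann sphere for each sheet, with its end at infinity. Each catenoid $e$ joins a ceiling, with coordinate $u'$, to a floor or cap, with coordinate $u$. Let $c_e$ now denote its coefficient on the ceiling. We glue the spheres and their spin bundles by
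\[
(u-u_e)(u'-u_e')=b^2c_e^2,\qquad\sqrt{du'}=\frac{ibc_e}{u-u_e}\sqrt{du}.
\]
The parameters are the $c_e$, and the positions on each sheet up to translation. They are complex numbers close to their limit values. There are $r$ sheets and $r$ catenoids, hence $2r$ parameters.

On each sphere write $s_1=i\sigma_1\sqrt{du/b}$ and $s_2=\sigma_2\sqrt{du/b}$. We require that $(\sigma_1,\sigma_2)$ equal $(0,1)$ at infinity on the ceilings, and $(1,0)$ on the other sheets. The gluing expresses the principal part of $\sigma_i$ at one side of a neck through its regular part at the other side. This linear system is a contraction for small $b$, so $\sigma_1,\sigma_2$ exist, are unique, and are holomorphic in $b$ and the parameters. Up to $O(b^2)$,
\[
(\sigma_1,\sigma_2)=\Big(-ib\sum\frac{c_e}{u'-u_e'},\,1\Big)\ \text{ on ceilings},\qquad
(\sigma_1,\sigma_2)=\Big(1,\,ib\sum\frac{c_e}{u-u_e}\Big)\ \text{ elsewhere.}
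\]
For fixed $b\neq0$ this defines a holomorphic map to $\cW$.

Its image contains $M_n$ for $n$ large. Indeed, plumbing parametrizes all pointed curves near the nodal one, and attaching a leaf is only a change of coordinate around its end. We normalize the coordinate of each sheet by the leading coefficient of $\om_1$ or $\om_2$ at its end. The resulting parameters converge to those of the limit configuration.

Prescribing $L$ amounts to prescribing the integrals around the necks of $dh$, of $\om_1/b$ on the ceilings, and of $\om_2/b$ on the other sheets. The last two sets of integrals satisfy one relation for each sheet, which leaves $2r$ equations. They extend holomorphically to $b=0$, where they fix the $c_e$ and reduce to (\ref{force}). By Lemma~\ref{config}, the Jacobian there is invertible. So for small $b$ the solution is locally unique and is a regular point of $L$. The equations commute with complex conjugation, so the solution is real. Conjugation on the spheres then gives the required involution.

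On each sheet of the cycle, the fixed set consists of two arcs from $u_{\rm in}$ to $u_{\rm out}$. One is the {\it inner} segment. The other, {\it outer} arc passes through the end of the sheet. Each arc passes through the ends of the leaves attached along it. On the fixed set $\om_1,\om_2,dh$ are real, and $\om_1,\om_2$ have zeros and poles of even order. So $\om_1$ and $\om_2$ have a common constant sign along each oriented oval.

By (\ref{D}) and the definition of $u$, this sign is positive on the outer arc of a ceiling or cap, and on the inner arc of a floor. It is negative on the remaining arcs. Hence there are two ovals $O_+$ and $O_-$, each crossing $A$ once. By Lemma~\ref{config}, $O_-$ contains exactly the floors. So $M_n$ is symmetric.

It remains to see that the type determines the limit configuration. The order of the ceilings on $O_+$ is the order of the slabs along the cycle. The waist of a tube of the cycle belongs to $\cK$ and crosses $O_+$ once. So the number $t$ of the arc it crosses gives its size, and $t>0$ exactly when the cycle goes up through it.

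Let $t_-,t_+$ be the numbers of the arcs before and after the cap, so that $t_--t_+=a_r>0$. If the cap is on the cycle, then $t_->0>t_+$. If it is a leaf, Lemma~\ref{config} places it between the end of a ceiling and a tube that rises from that ceiling. Then $t_+>0$ if this ceiling precedes the cap, and $t_-<0$ if it follows the cap. These three cases exclude each other. So the type determines the graph and the position of the cap, and with $a$ it determines all the sizes. Lemma~\ref{config} then determines the points $u_e$.
\end{proof}

\section{Openness.}\label{open}

\begin{theorem}\label{thopen}
Every $M\in\cA$ is isolated in its fiber of $L$. No genericity of $a$ is assumed.
\end{theorem}
\begin{proof}
Suppose not. Let $Y$ be the set of surfaces in $\cA$ that have the same $a$ and $b$ as $M$ and are not isolated in their fibers. It is closed in $\cA$. By Lemma~\ref{clopen}, each point of $Y$ lies on a germ of analytic curve contained in $Y$ and in a fiber of $L$.

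In the coordinate where $A$ has period $1$, let $\alpha_i\neq0$ be the coefficient of the double pole of $\om_1$ or $\om_2$ at $z_i$. Put $\Theta=\prod\alpha_i$. Consider a sequence in
\[
Y'=Y\cap\{\Im\tau\geq\tfrac12\Im\tau(M)\}.
\]
On each component of a tree, multiply the scale by the size of the component in the coordinate $z$. Cross a node away from the root. As $m=1$, this product changes by a bounded factor if the scale increases, and by a factor tending to zero if the scale decreases. On the component that contains $z_i$, the product is comparable to $|\alpha_i|$. So each $\alpha_i$ is at most a constant times the largest scale on the root.

If $\La\to\infty$, Proposition~\ref{large} gives $P\to+\infty$, together with upper bounds of order $\log P$ for $\Im\tau$ and $\log|\Theta|$.

Suppose that $\La$ is bounded. If the root were a cycle, then $\g=\pm A$, and Lemma~\ref{cycle} would give $b\to0$. So the root is a nonflat torus, with scale comparable to $1$. Hence $\Im\tau$, $P$ and $\Theta$ are bounded. If moreover $\Theta$ stays away from zero, no end lies beyond a node where the scale decreases. The components on the way to an end are then flat, with a single pole each. So the ends do not collide, and the sequence converges in $\cA$.

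It follows that $\log|\Theta|-P$ is bounded above on $Y'$. For small $\eta>0$, the function
\[
\Im\tau+\eta\,(\log|\Theta|-P)
\]
therefore attains its maximum over $Y'$ on a compact set $Y''$, on which $\Im\tau>\frac12\Im\tau(M)$. This function is harmonic on our analytic curves. So $Y''$ contains the germ through each of its points.

Now maximize $|e^{2\pi i\tau}|^2+\sum|\alpha_i|^2+\sum_{i>1}|\wp(z_i-z_1)|^2$ over $Y''$. On the germ through a maximum point, $\tau$, the $\alpha_i$ and the $z_i-z_1$ are constant. Together with the integrals of $s_1^2$ and $s_2^2$ along $A$, they determine $s_1,s_2$ up to finitely many choices. This is a contradiction.
\end{proof}

Thus the germ of $L$ at each point of $\cA$ is a finite holomorphic map between manifolds of the same dimension. Such a germ is open. It has a local degree, which counts the nearby preimages with multiplicity, and which equals one only at regular points \cite{gh}.

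\section{The proof of Theorem~\ref{main}.}\label{end}

\begin{proposition}\label{sym}
If $a$ is generic and $f_0$ is transcendental, every surface in $\cA(a,f_0)$ is symmetric.
\end{proposition}
\begin{proof}
Let $\cC$ be as in Theorem~\ref{thproper}. Call a point of $\cC$ {\it good} if it is symmetric and is a regular point of $L$. The good points form an open set, since near one of them a solution and its conjugate coincide by local uniqueness. By Theorems~\ref{thproper} and \ref{thcat}, all points of $\cC$ with small $b$ are good.

Suppose that some point is not good. By properness there is one, $M_*$, with least value $b_*$ of $b$. For $b$ slightly less than $b_*$, with $a$ and $f$ fixed, the solutions near $M_*$ belong to $\cC$ and are good. Their number is the local degree of $L$ at $M_*$, and they form arcs that converge to $M_*$. So $M_*$ is symmetric. As it is not good, the local degree is at least two.

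Take two of these arcs. By properness and regularity, they continue as disjoint arcs of good points over the whole interval $0<b<b_*$. Both have the type of $M_*$. As $b\to0$, this contradicts Theorem~\ref{thcat}.
\end{proof}

Let $M\subset\R^3$ be a complete embedded minimal surface with finite total curvature and genus one. By \cite{sch}, it has $r\geq3$ ends. Suppose that $r\geq4$. Make the ends horizontal and label them by increasing height, so that $a_1\leq\dots\leq a_r$. If $r$ is odd, we may assume that $a_2+a_r\geq0$. Indeed, otherwise $a_1+a_{r-1}<0$, and we reflect $M$ in a horizontal plane.

Let $W$ be the closure of the component of $\R^3-M$ that contains the region between the first two ends. Its slabs are $\{z_{2j-1},z_{2j}\}$, and $z_r$ is a cap if $r$ is odd. The other component is connected. So for each slab it contains a proper curve that comes from infinity just below the slab and returns to infinity just above it. This curve links the loop of that slab and of no other, so the slab loops are independent in $H_1(W,\R)$. By Lemma~\ref{LR}, we can rotate $M$ about a vertical axis so that $b>0$. Thus $M\in\cA$.

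The vector $a$ is a limit of generic vectors. By Theorem~\ref{thopen} and Lemma~\ref{clopen}, $M$ is a limit of surfaces in $\cA$ with generic growths and transcendental $f$. By Proposition~\ref{sym}, $M$ is symmetric.

The involution preserves $dx_1$ and $dx_3$ and reverses $dx_2$. So the oval $O_-$ lies in a vertical plane, and $N$ is tangent to this plane along it. The $k\geq2$ floors cut $O_-$ into $k$ disjoint proper arcs. At every floor $N$ points up, so the oriented tangent of $O_-$ has the same horizontal limit at all of them. Hence all the arcs cross the plane in the same direction, say from left to right, each going from one floor to the next floor in the cyclic order of $O_-$.

Disjoint arcs that cross a plane from left to right have the same order by height on both sides. So a cyclic permutation of the $k\geq2$ floors preserves their order by height. This is impossible, and Theorem~\ref{main} is proved.\qed

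\end{document}
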